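\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\MM}{\mathcal M}
\newcommand{\bM}{\overline M}
\newcommand{\ep}{\varepsilon}
\newcommand{\rto}{\dashrightarrow}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}
\title{Rational contractions of moduli spaces of pointed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

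\begin{abstract}
We characterize the rational contractions of the moduli spaces
$\bM_{0,n}$: they are the projective varieties that can be parametrized
over $\Q$, with irreducible general fiber, subject to Galois conditions on
divisors. Each of them is also a rational contraction of $\bM_{g,n}$, for
every genus $g$ and all large $n$. Its Cox ring and its effective cone
therefore occur inside those of $\bM_{g,n}$.
\end{abstract}
\maketitle

In \cite{Mi} the tropical moduli space $\MM_{0,n}$ is described through
double ratios, that is, through its projections to the tripod $\MM_{0,4}$.
The rays of $\MM_{0,n}$ are the boundary divisors of the complex space
$\bM_{0,n}$. We use their images in products of tripods as a supply of
valuations from which all other valuations can be built. We then find the
same supply in positive genus, where there are no cross-ratios.

\section{Introduction: rational contractions}
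We work over $\C$. In Definitions \ref{contr} and \ref{chart} and in Lemmas
\ref{stable}, \ref{proj} and \ref{double} we allow any algebraically closed
ground field $k$ of characteristic zero.

A {\em divisorial valuation} of a function field is the order of vanishing
along a prime divisor of some normal model. Proportional valuations are
identified. The restriction of a divisorial valuation to a subfield
containing $k$ is trivial or divisorial, see \cite[Lemma 4.1]{BHJ}.

\begin{defn}\label{contr}
Let $M$ be a normal projective variety and $k\subset K\subset k(M)$ a
subfield. A prime divisor $G\subset M$ is {\em horizontal} if $\ord_G$ is
trivial on $K$, and {\em vertical} otherwise. A divisorial valuation of $K$
is {\em visible} if it is the restriction of some $\ord_G$. The field $K$ is
{\em complete} if it contains every rational function on $M$ without
horizontal poles.

A dominant rational map $f:M\rto X$ to a normal projective variety is a
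{\em rational contraction} if $k(X)$ is complete and all prime divisors of
$X$ are visible.
\end{defn}

This restates the definition of Hu and Keel \cite{HK}. Surjective morphisms
with connected fibers are contractions, and so are compositions of
contractions. For a Cartier divisor $L$ on $X$ we have
\begin{equation}\label{h0}
H^0(M,f^*L)=H^0(X,L).
\end{equation}
Indeed, a section on the left has no horizontal poles, so it lies in $k(X)$,
and its orders along the divisors of $X$ can be read off on $M$.

Hu and Keel asked whether $\bM_{0,n}$ is a Mori dream space. Castravet and
Tevelev \cite{CT} showed that for large $n$ it is not, by contracting it to a
toric surface blown up at the identity of the torus. The closest predecessor
of our results is \cite{CLTU}, where arbitrary projective toric varieties
blown up at the identity are obtained in this way and the effective cone of
$\bM_{0,n}$ is shown not to be polyhedral for $n\ge10$. See \cite{Br} for
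$\bM_{0,7}$, and \cite{Mul} for non-polyhedral effective cones in positive
genus. We determine the whole class of varieties that can appear.

\begin{defn}\label{split}
A normal projective geometrically irreducible variety $X$ over $\Q$ is
{\em split unirational} if there is a dominant rational map
$\phi:\A^N\rto X$ over $\Q$ with irreducible general fiber, and the following
conditions hold.
\begin{enumerate}
\item $\Aut(\C)$ acts trivially on the divisor class group of $X_\C$.
\item Each prime divisor of $X_\C$ is dominated by a hypersurface of
$\A^N_\C$, or else by a geometrically irreducible divisor on a normal model
of $\Q(\A^N)$.
\item Each vertical irreducible hypersurface $G\subset\A^N_\C$ is defined over
$\Q$, or else is the {\em pull-back} of a prime divisor $E\subset X_\C$. The
latter means that $G$ dominates $E$ with multiplicity one and no other
hypersurface dominates $E$.
\end{enumerate}
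\end{defn}

Conditions (2) and (3) hold automatically for all but finitely many divisors.
Nothing is required of the base locus of $\phi$, and $X$ need not be
rational.

\begin{theorem}\label{main}
Let $X$ be split unirational and let $g\ge0$. Then $X_\C$ is a rational
contraction of $\bM_{g,n}$ for all sufficiently large $n$.
\end{theorem}

\begin{theorem}\label{iff}
A normal complex projective variety is a rational contraction of some
$\bM_{0,n}$ if and only if it has a split unirational model over $\Q$.
\end{theorem}

In particular every $\bM_{0,m}$ is a contraction of $\bM_{g,n}$ for large
$n$. By contrast, for $g\ge2$ every nonconstant {\em regular} contraction of
$\bM_{g,n}$ is a forgetful map followed by a birational morphism \cite{GKM}.
Equation \eqref{h0} gives the following consequence.

\begin{cor}\label{cox}
Let $X$ be smooth and split unirational. For every $g$ and all large $n$, the
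Cox ring of $X_\C$ is the part of the Cox ring of $\bM_{g,n}$ whose degrees lie
in a subgroup $f^*\Pic X_\C\cong\Pic X_\C$. The cone of effective divisors of
$X_\C$ is a linear section of that of $\bM_{g,n}$.
\end{cor}

\section{The tripod and its valuations}
In this section we encode arithmetic operations geometrically. This general
idea goes back to von Staudt and Mn\"ev, cf. \cite{Va}.

An {\em arc} is a point $\alpha\in\kappa((\ep))^r$, where $\kappa\supset k$ is
a field, whose coordinates are algebraically independent over $k$. It
{\em represents} the valuation $h\mapsto\ord_\ep h(\alpha)$ of
$k(x_1,\dots,x_r)$.

\begin{lem}\label{stable}
Suppose that $\alpha$ represents a divisorial valuation. There is a number
$e$ with the following property. If $\kappa'\supset\kappa$ and
$\alpha'\in\kappa'((\ep))^r$ is congruent to $\alpha$ modulo $\ep^e$, then
$\alpha'$ is an arc, and $h(\alpha')$ has the same leading term as
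$h(\alpha)$ for every nonzero $h\in k(x)$.
\end{lem}
\begin{proof}
Choose a normal affine model with coordinate ring $A=k[a_1,\dots,a_l]$ on
which the divisor has the prime ideal $(a_1)$. Write the $a_i$ with a common
denominator $q\in k[x]$. For large $e$ we have $q(\alpha')\ne0$, and each
$a_i(\alpha')$ has the same leading term as $a_i(\alpha)$. Thus $\alpha$ and
$\alpha'$ give homomorphisms $A\to\kappa'[[\ep]]$ with the same reduction
modulo $\ep$, and this reduction has kernel $(a_1)$. A nonzero element of $A$
is $a_1^jb$ with $b\notin(a_1)$, so it has the same nonzero leading term at
both points. It remains to pass to fractions.
\end{proof}

\begin{defn}\label{chart}
A {\em chart} of dimension $r$ on $M$ is a tuple $z=(z_1,\dots,z_r)$ of
algebraically independent rational functions such that $k(z)$ is complete and
all prime divisors of the torus $\Gm^r$ are visible.
\end{defn}

\begin{lem}\label{proj}
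Let $z_1,\dots,z_r,t_1,\dots,t_l$ be algebraically independent. Suppose that
$k(z,t)$ is complete and that all prime divisors of $\Gm^r\times(\PP^1)^l$ are
visible. Then $z$ is a chart, and every nontrivial restriction of a visible
valuation of $k(z,t)$ is visible in it.
\end{lem}
\begin{proof}
A function without $k(z)$-horizontal poles lies in $k(z,t)$. It has no poles
on the generic fiber $(\PP^1)^l$, so it lies in $k(z)$. The assertions about
visibility follow by restriction.
\end{proof}

Label the legs of the tripod $\MM_{0,4}$ by $0,1,\infty$. An integer point of
$\MM_{0,4}^r$ has a {\em standard arc}. If its $i$th coordinate is at distance
$c>0$ from the vertex, we put
$$z_i=\ep^c\xi_i,\qquad z_i=1+\ep^c\xi_i\qquad\text{or}\qquad z_i=\ep^{-c}\xi_i$$
according to the leg. At the vertex we put $z_i=\xi_i$. Here and below the
letters $\xi$ denote independent variables. For a point other than the origin
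this arc represents a divisorial valuation, which we call {\em standard}.

Choose the local parameter $z_i$, $z_i-1$ or $1/z_i$ in each coordinate
accordingly. The standard valuation is characterized by its values on these
parameters together with the algebraic independence of their initial forms.
Independence holds, in particular, when the initial forms are nonconstant
functions of disjoint sets of variables.

A chart has {\em level} $(l_0,l_1,l_\infty)$, where all $l_p\ge1$, if a
standard valuation is visible whenever each of its coordinates on the leg $p$
is at distance at most $l_p$. A M\"obius transformation permuting
$0,1,\infty$, applied to all coordinates, gives a chart with the permuted
level.

\begin{lem}\label{double}
If $(u_1,\dots,u_r,u'_1,\dots,u'_r)$ is a chart of level $(l_0,l_1,l_\infty)$,
then the products $z_i=u_iu'_i$ form a chart of level $(2l_0,l_1,2l_\infty)$.
\end{lem}
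\begin{proof}
Apply Lemma \ref{proj} with $t=u'$. The divisors $t_i=0,\infty$ are standard,
with $u_i$ and $u_i'$ at distance one on the two legs $0$ and $\infty$. To
place $z_i$ on the leg $0$ or $\infty$, divide the required distance between
$u_i$ and $u'_i$. To place it on the leg $1$ or at the vertex, put both $u_i$
and $u_i'$ at the required point. In each case the initial form of the local
parameter is a nonconstant function of $\xi_i,\xi'_i$.
\end{proof}

The next proposition is the only place where curves enter. It is proved in
Section \ref{curves}.

\begin{prop}\label{base}
For all $g$ and $r$ there is a chart of dimension $r$ and level $(1,1,1)$ on
some $\bM_{g,n}$.
\end{prop}

Fix $g$. Call a finite set of divisorial valuations of $\C(x_1,\dots,x_r)$
{\em realizable} if all its members are visible in one chart $x$ on some
$\bM_{g,n}$. Proposition \ref{base} and repeated use of Lemma \ref{double}
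show that every finite set of standard valuations is realizable. Call a
divisorial valuation {\em unirational} if it is represented by an arc with
coefficients in a field $\Q(\xi_1,\dots,\xi_l)$.

\begin{prop}\label{unirat}
Every finite set of unirational valuations is realizable.
\end{prop}
\begin{proof}
{\em Monomials.} Let $\mu:\Gm^l\to\Gm^r$ be a homomorphism and $(w,t)$ a
standard arc in $\Gm^r\times\Gm^l$. The arc $w\mu(t)$ represents a trivial or a
divisorial valuation. In the second case we say that the valuation is of
{\em monomial type}.

Take finitely many such valuations $v_j$, with homomorphisms $\mu_j$, and set
$y=w\prod_j\mu_j(t_j)$, using a separate group of variables $t_j$ for each $j$.
Give $(w,t_j)$ the standard arc of $v_j$, and put all other variables at
distance $e$ on the leg $1$. By Lemma \ref{stable}, for large $e$ this standard
valuation restricts to $v_j$ on $\C(y)$. In the coordinates $(y,t)$, the
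divisors on which a coordinate of $t$ is $0$ or $\infty$ are toric, hence
standard in $(w,t)$. By Lemma \ref{proj}, finite sets of monomial type are
realizable.

{\em Polynomials.} Now take finitely many divisorial valuations represented by
arcs $\alpha(\ep,\xi)$ with coordinates in $\Z[\ep^{\pm1},\xi_1,\dots,\xi_l]$.
Each coordinate is a difference of two sums of at most $J$ monomials with
coefficient one. Consider the linear map
$$x_i=\sum_{j=1}^J(y_{ij}-y'_{ij}).$$
For a given $\alpha$ pad all the sums to length $J$ with the monomial $\ep^e$,
and assign the monomials to the variables $y_{ij},y'_{ij}$. Substitute
$\ep\xi_0$ for $\ep$, and multiply each coordinate by $1+\ep^e\xi$ with a new
variable $\xi$. The result has the form $w\mu(t)$ considered above. As $e$
grows its image converges to $\alpha(\ep\xi_0,\xi)$, which represents the same
valuation as $\alpha$. So each of our valuations is the restriction of one of
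monomial type.

The kernel of the linear map has a basis of vectors with exactly two nonzero
entries, $y_{ij}=y'_{ij'}=1$. Complete $x$ to linear coordinates $(x,t)$
adapted to this basis. The divisor at infinity in the direction of such a
vector is represented by
$$y_{ij}=\ep^{-1}\xi_0(1+\ep\xi),\qquad y'_{ij'}=\ep^{-1}\xi_0(1+\ep\xi'),$$
the other coordinates being independent variables. It is of monomial type, and
so are the coordinate hyperplanes. Lemma \ref{proj} shows that our set is
realizable.

{\em Fractions.} By Lemma \ref{stable}, a unirational valuation is represented
by a truncated arc $(P_1/P_0,\dots,P_r/P_0)$ with $P_0\in\Z[\xi]$ and
$P_i\in\Z[\ep^{\pm1},\xi]$. Put $x_i=X_i/X_0$. With a new variable $\xi_0$, the
polynomial arc $X_i=\xi_0P_i$ represents the product of the given divisor with
$\Gm$. The divisors $X_0=0,\infty$ of $\Gm^r\times\PP^1$ are represented by
the polynomial arcs $X_i=\ep^{\pm1}\xi_i$. We conclude by Lemma \ref{proj} once
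more.
\end{proof}

\section{Charts on $\bM_{g,n}$}\label{curves}
In genus zero one can take for Proposition \ref{base} the cross-ratios of $r$
disjoint quadruples of marked points. The construction below works in all
genera. It replaces the cross-ratio by a rational function on the generalized
Jacobian of the curve with two points identified.

Put $d=2g+3$ and $n=3+32dr$. Name three of the marked points $a,b,c$, and
divide the others into $16r$ {\em blocks} $(p_1,\dots,p_d,q_1,\dots,q_d)$. For
a block on a general curve $C$ write $P=\sum p_i$ and $Q=\sum q_i$. There is a
unique effective divisor $D_P$ of degree $g$, and a function $\varphi_P$ unique
up to a scalar, such that
$$\dv\varphi_P=P-(d-g)c-D_P.$$
Each block thus gives a rational function
$$u=\frac{\varphi_P(a)\,\varphi_Q(b)}{\varphi_P(b)\,\varphi_Q(a)}$$
on $\bM_{g,n}$. We combine these functions in four rounds. In each round the
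functions of the previous one are grouped into pairs, and a prime marks the
second member of a pair:
\begin{equation}\label{rounds}
\begin{gathered}
z=\frac{1-u'}{1-u},\qquad z_{(1)}=zz',\qquad
z_{(2)}=(1-z_{(1)})(1-z'_{(1)}),\\
y=(1-1/z_{(2)})(1-1/z'_{(2)}).
\end{gathered}
\end{equation}
This produces $r$ functions $y_1,\dots,y_r$. We claim that they form the
required chart.

Let $B$ be the variety whose points are an automorphism-free curve
$(C,a,b,c)\in M_{g,3}$ together with $32r$ divisor classes of degree $d$ on $C$.
The classes of the divisors $P,Q$ define a map $\bM_{g,n}\rto B$, which is
proper over $B$. Let $M_k$ be its geometric generic fiber, where
$k=\overline{\C(B)}$. Prime divisors of $M_k$ lie over prime divisors of
$\bM_{g,n}$. Hence Proposition \ref{base} is a consequence of the next two
lemmas.

\begin{lem}\label{fiber}
The functions $y_i$ form a chart of level $(1,1,1)$ on $M_k$.
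\end{lem}
\begin{proof}
Let $\Pi$ be the product of the $32r$ linear systems. On each of them
$x_0=\varphi(a)$ and $x_1=\varphi(b)$ are independent linear forms. Using
primes for the second system of a block, we have $u=x_0x'_1/x_1x'_0$. The
variety $M_k$ maps birationally onto the smooth variety $\widetilde\Pi$ of
ordered divisors, which is a Galois cover of $\Pi$ with group $(S_d)^{32r}$.
This group acts on $M_k$. All prime divisors of $\Pi$ are visible, and hence so
are those of the torus with coordinates $u$.

The general fiber of $u$ on $\widetilde\Pi$ is irreducible, and so is $M_k$.
Indeed, fix $u$ and $Q$ in one block. Then $P$ runs through the complete linear
system of a line bundle of degree $2(g+1)+1$ on the nodal curve $C/(a\sim b)$.
This bundle is very ample. In characteristic zero the monodromy of the
hyperplane sections of an irreducible projective curve is the full symmetric
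group \cite[III.1]{ACGH}. The same applies with $P$ and $Q$ exchanged.

Let $I$ be a set of at least two marked points that contains exactly one of
$a,b,c$ and omits at least $g$ points of every $d$-tuple. The locus where the
points of $I$ coincide dominates $B$, and the boundary divisor $\delta_I$ is
obtained by blowing it up. So the order of vanishing along any component of
this locus in $\widetilde\Pi$ is visible. Such a component is a product over the
blocks. Therefore nonconstant initial forms of functions of different blocks
are algebraically independent. We use three choices of $I$.
\begin{enumerate}
\item[(A)] Take $a$ and, from each block, either $p_1$ or $q_1$ or nothing. The
order of $u$ is $1$, $-1$ or $0$ respectively. This gives all standard
valuations of $k(u)$ at distances at most one on the legs $0$ and $\infty$.
\item[(B)] Take $c$ and the points $p_i,q_i$ with $i>g$ of two blocks. On this
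locus $\varphi_P$ and $\varphi_Q$ are constant for these blocks. So $1-u$ and
$1-u'$ vanish there, and by symmetry they have the same order. This gives the
standard valuation with $u,u'$ at distance one on the leg $1$ and all other
coordinates at the vertex.
\item[(C)] Take $\{a,p_1,q_1\}$ or $\{b,p_1,q_1\}$ in one block. On $\Pi$ this
gives the exceptional divisor over $x_0=x_0'=0$ or over $x_1=x'_1=0$.
\end{enumerate}

The generic fiber of $u$ on $\Pi$ is birational to a product of projective
spaces, one for each block. Such a space consists of pairs of sections, up to a
common scalar, with $x'_0=x_0$ and $x_1'=ux_1$. Its prime divisors come from
$\Pi$, except for the hyperplanes $x_0=0$ and $x_1=0$, which are the divisors in
(C).

Suppose that $h\in k(M_k)$ has no horizontal poles for $k(u)$. The same holds
for its Galois conjugates and for the coefficients of its characteristic
polynomial over $k(\Pi)$. These coefficients have no poles on the product of
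projective spaces, so they lie in $k(u)$. Since the general fiber is
irreducible, $h\in k(u)$. Thus $u$ is a chart.

Apply Lemma \ref{proj} to the functions $z$ of \eqref{rounds}, with $t=1-u$.
The divisors $t=0$ are given by (B). The divisors $t=\infty$, $u=0$ and $u'=0$
are given by (A). So $z$ is a chart. In (A) we may place $u$ on the leg
$\infty$, or $u'$ on the leg $\infty$, or both on the leg $0$. This places $z$ at
distance one on the leg $0$, $\infty$ or $1$ respectively, and the choices for
different pairs are independent. Hence $z$ has level $(1,1,1)$. By Lemma
\ref{double} the remaining three rounds preserve this property.
\end{proof}

The purpose of those three rounds is to absorb the poles and zeros that the
functions $u$ have over divisors of $B$.

\begin{lem}
The field $\C(y)$ is complete on $\bM_{g,n}$.
\end{lem}
\begin{proof}
Let $h$ have no horizontal poles for $\C(y)$. By Lemma \ref{fiber} and Galois
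descent, $h\in\C(B)(y)$. If $g=0$ then $B$ is a point and we are done. In
general Lemma \ref{fiber} also shows that $h$ has no pole along a divisor of
$B\times\A^r$ that dominates both factors.

Let $S$ be a prime divisor of the base. Suppose that on some prime divisor
$G\subset\bM_{g,n}$ over $S$ the $y_i$ are finite and algebraically independent
over $\C(S)$. Then $G$ is horizontal and lies over $S\times\A^r$, so $h$ has no
pole along $S\times\A^r$. We find such a $G$ for sufficiently many $S$.

First let $S\subset B$ dominate $M_{g,3}$. The linear systems form a bundle of
products of projective spaces over $B$. Choose $G$ over the preimage of $S$ in
this bundle. Call a function of some of the blocks {\em good} if its
restriction to $G$ is finite and depends nontrivially on the fiber coordinates
of those blocks. Good functions of disjoint sets of blocks are algebraically
independent over $\C(S)$. A good function remains good when multiplied by a
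function of other blocks whose restriction is neither $0$ nor $\infty$.

The divisor $S$ dominates the pair of Picard varieties of every block, with at
most one exception. So at most one of the functions $z$ is not good. If it leads
to a function $z_{(1)}$ that is not good, then $z_{(1)}$ restricts to $0$ or
$\infty$. If the resulting $z_{(2)}$ is not good either, it restricts to
$\infty$. But then $1-1/z_{(2)}$ restricts to $1$. So all the $y_i$ are good.
As $B$ has proper connected fibers over $M_{g,3}$, we conclude that
$h\in\C(M_{g,3})(y)$.

Next let $S\subset\bM_{g,3}$ be a prime divisor whose general point is an
irreducible curve, possibly nodal, and let $G$ be its preimage. A general line
bundle of degree $g$ on such a curve has $h^0=1$ and $h^1=0$, and its section
vanishes neither at $a$ nor at $b$. So each $u$ extends to the general point of
$G$, where it is a nonconstant function of its own block.

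Finally let $S$ be one of $\delta_{ab},\delta_{ac},\delta_{bc}$. Take
$G=\delta_I$, where $I$ consists of the two colliding points and the points
$p_1,q_1$ of every block. The divisors $D_P,D_Q$ stay away from the collision.
In an affine coordinate on the rational tail, $u$ restricts to
$$\frac{(a-p_1)(b-q_1)}{(b-p_1)(a-q_1)},\qquad\frac{a-p_1}{a-q_1}
\qquad\text{or}\qquad\frac{b-q_1}{b-p_1}$$
respectively, times a nonzero factor that does not depend on the tail. In both
of the last two cases the functions $u$, and hence the $y_i$, are algebraically
independent over $\C(S)$.

Fix a general value of $y$. For a general curve $C$ the function $h$ has no
poles on $C^3$, so it depends only on $C$. As a function of $C$ it has no poles
in the interior of the moduli space or along the divisor of irreducible nodal
curves. Such a function is constant. For $g=1$ it is regular on the projective
$j$-line. For $g=2$ it has no poles in codimension one on the projective space
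of binary sextics. For $g\ge3$ the boundary of the Satake compactification of
$M_g$ has codimension at least two. Thus $h\in\C(y)$.
\end{proof}

\section{Split unirational varieties}
To complete the fibers of a parametrization we need valuations that are neither
unirational nor defined over $\Q$. They can be made visible, at the price of
some extra functions on the fibers. The next lemma describes these functions.
The substitution \eqref{nagata} in its proof is the one behind Nagata's
counterexample to Hilbert's fourteenth problem \cite{Na}.

\begin{lem}\label{key}
Let $N\ge2$. Take a nonempty finite set of prime divisors on normal models of
$\Q(x_1,\dots,x_N)$, and let $\Sigma$ be the set of valuations of $\C(x)$ given
by their complex components. Then for some $n$ there are an embedding
$\C(x)\subset\C(\bM_{g,n})$ and functions $F_v$, $v\in\Sigma$, with the
following properties.
\begin{enumerate}
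\item[(a)] All hypersurfaces of $\A^N$ and all $v\in\Sigma$ are visible.
\item[(b)] Let $\C\subset K\subset\C(x)$. A function on $\bM_{g,n}$ without
$K$-horizontal poles is a finite sum $\sum_mh_m\prod_vF_v^{m_v}$, where
$h_m\in\C(x)$ and $m\in\Z^\Sigma$ has sum zero on every Galois orbit. Each $h_m$
has no poles along $K$-horizontal hypersurfaces of $\A^N$, and
$v(h_m)\ge-m_v$ for all $K$-horizontal $v\in\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
{\em The construction.} By the primitive element theorem the given divisors are
birational to distinct hypersurfaces in $\PP^N_\Q$. Let $\{H=0\}$ be their
union. It has complex components $Z_v=\{H_v=0\}$ of degrees $\delta_v$, indexed
equivariantly by $\Sigma$. Put $\delta=\sum\delta_v$.

The completed local ring of each given divisor is isomorphic to that of its
hypersurface. Approximate the images of $x_1,\dots,x_N$ in these finitely many
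completions simultaneously by rational functions $R_j/R_0$, where
$R=(R_0,\dots,R_N)$ is a vector of forms of equal degree over $\Q$. By Lemma
\ref{stable} we may assume that the expansion of $(R_j/R_0)$ along $Z_v$
represents $v$, with multiplicity one.

Choose rational coordinates $s_0,\dots,s_N$ in which $H$ is monic in $s_N$. Fix
an integer $q>\delta$. In the affine space $s_0=1$ with coordinates
$s_1,\dots,s_{N-1}$, choose a rational translate of the grid
$\{1,\dots,q\}^{N-1}$ that avoids the discriminant of $H$. Let
$z_i\in\overline\Q^{N+1}$, $i\in I$, be the points of $\{H=0,\ s_0=1\}$ over the
grid. Let $I_v$ index those on $Z_v$, so that $|I_v|=\delta_vq^{N-1}$. For a
form $Q$ prime to $H$, over any extension of $\C$, we have
\begin{equation}\label{grid}
\sum_{i\in I}\mult_{z_i}Q\le\delta q^{N-2}\deg Q.
\end{equation}
Indeed, the resultant of $H$ and $Q$ in $s_N$ is nonzero and has degree at most
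$\delta\deg Q$. Its multiplicity at a grid point is at least the sum of the
multiplicities of $Q$ above that point. The multiplicities of a nonzero
polynomial on the grid add up to at most $q^{N-2}$ times its degree
\cite{DKSS}.

Consider $Y=\A^{N+1}\times\A^{N+1}\times\A^I$ with coordinates $(y,w,\lambda)$.
Let the Galois group permute the $\lambda_i$ as it permutes the $z_i$. With this
structure $Y$ is an affine space over $\Q$. Put
\begin{equation}\label{nagata}
s=w+\sum_{i\in I}\frac{z_i}{\lambda_i}.
\end{equation}
For any form $Q$, the order of $Q(s)$ along $\lambda_i=0$ is
$\mult_{z_i}Q-\deg Q$. Therefore
$$F_v=H_v(s)\prod_{i\in I}\lambda_i^{\delta_v}\prod_{i\in I_v}\lambda_i^{-1}$$
is a polynomial in $w,\lambda$ that is divisible by no $\lambda_i$. Set
$F=\prod F_v$ and, for a large integer $e$,
$$\Phi=y+F^{-e}R\Bigl(s\prod_{i\in I}\lambda_i\Bigr),\qquad x_j=\Phi_j/\Phi_0.$$
Where $F\ne0$ we may use $(\Phi,w,\lambda)$ as coordinates on $Y$.

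The functions $(\Phi,s,\lambda)$ are birational coordinates over $\Q$. Divide
them into groups: $\Phi$, $s$, and for each Galois orbit $O\subset\Sigma$ the
$\lambda_i$ with $i\in\bigcup_{v\in O}I_v$. Multiplying one group by
$\ep^{\pm1}$ at a generic point gives a unirational valuation, which we call a
{\em scaling valuation}. By Proposition \ref{unirat} we can embed $\C(Y)$ as a
complete subfield of some $\C(\bM_{g,n})$ so that the scaling valuations and all
hypersurfaces of $Y$ are visible.

{\em The extra functions.} Let $h$ have no $K$-horizontal poles. Then
$h\in\C(Y)$. As a function of $(w,\lambda)$ over $L=\C(\Phi)$ it has poles only
along $F=0$. Hence
$$h=\sum_{b\in\Z^I}\eta_b(s)\lambda^b,\qquad \eta_b\in L[s,1/H].$$
The scaling valuations are horizontal. They force each $\eta_b$ to be
homogeneous of degree zero, and each exponent $b$ that occurs to have sum zero
on every group.

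Along $\lambda_i=0$ the term $\eta_b\lambda^b$ has order
$b_i+\mult_{z_i}\eta_b$. Its leading coefficient is a function of
$s-z_i/\lambda_i$ times $\prod_{j\ne i}\lambda_j^{b_j}$. Since $\sum b_j=0$,
different terms cannot cancel. Write $\eta_b=Q\prod H_v^{m_v}$ with $Q$ a form
prime to $H$, so that $\deg Q=-\sum m_v\delta_v$. We get
$$\mult_{z_i}Q+m_v+b_i\ge0\qquad(i\in I_v).$$
Summing over $I$ and using \eqref{grid} gives $q\deg Q\le\delta\deg Q$. So $Q$ is
constant. The numbers $m_v+b_i$ are then nonnegative with sum zero, and so they
all vanish. It follows that $m$ has sum zero on every orbit and that
$$h=\sum_mh_m\prod_vF_v^{m_v},\qquad h_m\in\C(\Phi).$$

The products of the $F_v$ are linearly independent functions of $(w,\lambda)$.
So along a hypersurface of the $\Phi$-space, or a scaling valuation of $\Phi$,
the order of $h$ is the least of the orders of the $h_m$. Thus $h_m$ has no
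poles on a general line through the origin, including its two ends, and so
$h_m\in\C(x)$. For the same reason $h_m$ has no poles along $K$-horizontal
hypersurfaces of $\A^N$. All hypersurfaces of $\A^N$ are visible through their
cones.

{\em The divisors $H_v(s)=0$.} Expand along such a divisor using a uniformizer
of $Z_v\subset\PP^N$. The coefficients lie in $\C(Z_v)(s_0,\lambda,y)$. For large
$e$ the expansion of $x$ is as close as we wish to that of $(R_j/R_0)$. By Lemma
\ref{stable} the divisor restricts to $v$, which completes (a). By the same
lemma, $h_m$ has order $v(h_m)$ and leading coefficient in $\C(Z_v)$. The product
$\prod_uF_u^{m_u}$ has order $m_v$, and its leading coefficient is an element of
$\C(Z_v)$ times $\prod_u\prod_{i\in I_u}\lambda_i^{-m_u}$. Again different terms
cannot cancel. So the order of $h$ is $\min_m(v(h_m)+m_v)$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
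Forgetful maps are contractions, so it suffices to find one value of $n$. Take
$\phi$ as in Definition \ref{split}. Adding variables if necessary, we may
assume $N\ge2$. Put $K=\C(X)\subset\C(x)$. Resolve $\phi$ over $\Q$ by a smooth
projective variety $W$ with morphisms to $\PP^N$ and to $X$.

Let $\Sigma$ consist of the hyperplane at infinity, the horizontal divisors of
$W_\C$ that are exceptional over $\PP^N$, and the finitely many geometrically
irreducible divisors required in condition (2). Apply Lemma \ref{key}. All prime
divisors of $X_\C$ are visible. To prove that $K$ is complete, we show that a
nonzero coefficient $h_m$ in (b) has $m=0$ and lies in $K$.

A vertical member of $\Sigma$ is a whole orbit, so $m_v=0$ for it. Let
$\Sigma'$ be the set of horizontal members, and $E_v\subset W_\C$ the
corresponding divisors. The divisor
$$\dv h_m+\sum_{v\in\Sigma'}m_vE_v$$
is effective on a general fiber of $W\to X$. Its degree with respect to a
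polarization defined over $\Q$ is zero, because conjugate divisors have equal
degrees. So it has no horizontal components. Consequently $h_m$ is, up to a
constant, a product of powers of equations of vertical hypersurfaces. Moreover
$\nu(h_m)=-m$, where $\nu(f)=(v(f))_{v\in\Sigma'}$.

We claim that $\nu(f)$ is Galois invariant for the equation $f$ of any vertical
irreducible hypersurface. This is clear if the hypersurface is defined over
$\Q$. Otherwise it is the pull-back of some $E$. For $\sigma\in\Aut(\C)$,
condition (1) gives $\theta\in K$ with $\dv\theta=E-\sigma E$. On $\A^N$ the
function $\theta$ equals $f/\sigma f$ times a product of powers of equations of
hypersurfaces contracted by $\phi$. These are defined over $\Q$ by condition
(3). As $\nu(\theta)=0$, the vector $\nu(f)-\sigma\nu(f)$ is Galois invariant.
It also has sum zero on every orbit, so it vanishes. This proves the claim.

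Thus $m$ is Galois invariant and has sum zero on every orbit, so $m=0$. Finally,
$h_0$ has no poles on the irreducible general fiber of $W\to X$, so $h_0\in K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
One direction is Theorem \ref{main}. Conversely, let $f:\bM_{0,n}\rto X$ be a
contraction and $L$ a very ample divisor on $X$. Every divisor on $\bM_{0,n}$ is
linearly equivalent to a combination of boundary divisors, and these are defined
over $\Q$. By \eqref{h0} the section ring of $L$ is therefore defined over $\Q$,
and so are $X$ and $f$. A function algebraic over $K=\C(X)$ has no horizontal
poles. So $K$ is algebraically closed in $\C(\bM_{0,n})$, and the general fiber
is irreducible.

Let $G$ be a vertical prime divisor of $\bM_{0,n}$, and suppose that
$\sigma G\ne G$ for some $\sigma\in\Aut(\C)$. Then $G-\sigma G=\dv h$, and
$h\in K$ by completeness. The nonconstant function $h$ vanishes along some prime
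divisor $E\subset X$. This divisor is visible, and $h$ vanishes along every
divisor over it. Hence $G$ is the only divisor over $E$, and it has multiplicity
one. Treating the poles in the same way, we find $\dv h=E-\sigma E$ on $X$.

Now let $\phi$ be $f$ in the usual coordinates $M_{0,n}\subset\A^{n-3}$. A
divisor not defined over $\Q$ meets $M_{0,n}$, so we have just proved condition
(3). Each prime divisor $E\subset X$ lies under some $G$, and so $\sigma E$ is
equal or linearly equivalent to $E$. This is condition (1). Condition (2) holds
because $G$ is either a hypersurface of $\A^{n-3}$ or a boundary divisor.
\end{proof}

\begin{rmk}
We have not estimated $n$, and we make no claim of a converse to Theorem
\ref{main} for $g>0$. We also do not know whether conditions (2) and (3) can
always be achieved by changing $\phi$ once the other requirements of Definition
\ref{split} are met.
\end{rmk}

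\section{Surfaces and other examples}
Suppose that $X$ is birational to $\A^N$ over $\Q$, that the birational map
$\A^N\rto X$ contracts only hypersurfaces defined over $\Q$, and that it misses
only divisors defined over $\Q$. Then $X$ is split unirational. This covers
projective toric varieties, Grassmannians and the spaces $\bM_{0,m}$. For smooth
$X$ the property is preserved by blowing up a smooth geometrically connected
center over $\Q$. In dimension two Theorem \ref{iff} takes the following form.

\begin{prop}
A smooth complex projective surface is a rational contraction of some
$\bM_{0,n}$ if and only if it is obtained from the plane or a Hirzebruch surface
over $\Q$ by successively blowing up rational points.
\end{prop}
\begin{proof}
Such blow-ups are split unirational, as we have just seen. Conversely, a split
unirational surface is rational over $\C$ by Castelnuovo's theorem, and it has
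rational points. A $(-1)$-curve is the only effective divisor in its class, so
by condition (1) it is defined over $\Q$ and contracts to a rational point.
Continuing in this way we reach a form of the plane or of a Hirzebruch surface.
It has a rational point and trivial Galois action on its Picard group. All its
line bundles are therefore defined over $\Q$, and so the form is trivial.
\end{proof}

Thus the dimensions of linear systems of plane curves with assigned
multiplicities at given rational points are dimensions of complete linear
systems on one space $\bM_{g,n}$, and the genus may be chosen at will.

\begin{cor}
For every $g$ and all large $n$, the cone of effective divisors of $\bM_{g,n}$ is
not semialgebraic.
\end{cor}
\begin{proof}
Blow up the base points of the pencil of cubics through eight general rational
points. The ninth base point is also rational, and the resulting surface has
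infinitely many $(-1)$-curves. So the extremal rays of its effective cone that
have negative square form a countably infinite set. This is impossible for a
semialgebraic cone. Now apply Corollary \ref{cox}.
\end{proof}

Lastly, the contractions need not be stably rational. Take a general web of
quadrics in $\PP^3$ over $\Q$, and let $X$ be the double cover of the web that
parametrizes the rulings. A resolution of $X$ has torsion in $H^3(\,\cdot\,,\Z)$,
so $X$ is not stably rational \cite{AM}, \cite{Be}. A general line lies on
exactly one quadric of the web and selects one of its rulings. The resulting map
from the Grassmannian of lines to $X$ becomes a morphism with connected fibers
after a smooth Enriques surface is blown up \cite{Be}. This blow-up is split
unirational. Hence the Artin--Mumford threefold $X$ is a rational contraction of
$\bM_{g,n}$ for every $g$ and all large $n$.

\begin{thebibliography}{99}

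\bibitem{ACGH} Arbarello, E., Cornalba, M., Griffiths, P., Harris, J.,
Geometry of algebraic curves, Vol. I, Springer, 1985.

\bibitem{AM} Artin, M., Mumford, D., Some elementary examples of unirational
varieties which are not rational, Proc. London Math. Soc. {\bf 25} (1972),
75--95.

\bibitem{Be} Beauville, A., Vari\'et\'es rationnelles et unirationnelles. In
{\em Algebraic geometry -- open problems}, Lecture Notes in Math. 997, Springer,
1983, 16--33.

\bibitem{BHJ} Boucksom, S., Hisamoto, T., Jonsson, M., Uniform K-stability,
Duistermaat--Heckman measures and singularities of pairs, Ann. Inst. Fourier
{\bf 67} (2017), 743--841.

\bibitem{Br} Braun, L., The moduli space of stable rational curves with seven
marked points is not a Mori Dream Space, arXiv:2611.41144.

\bibitem{CLTU} Castravet, A.-M., Laface, A., Tevelev, J., Ugaglia, L., Blown-up
toric surfaces with non-polyhedral effective cone, J. Reine Angew. Math.
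{\bf 800} (2023), 1--44.

\bibitem{CT} Castravet, A.-M., Tevelev, J., $\overline M_{0,n}$ is not a Mori
dream space, Duke Math. J. {\bf 164} (2015), 1641--1667.

\bibitem{DKSS} Dvir, Z., Kopparty, S., Saraf, S., Sudan, M., Extensions to the
method of multiplicities, with applications to Kakeya sets and mergers, SIAM J.
Comput. {\bf 42} (2013), 2305--2328.

\bibitem{GKM} Gibney, A., Keel, S., Morrison, I., Towards the ample cone of
$\overline M_{g,n}$, J. Amer. Math. Soc. {\bf 15} (2002), 273--294.

\bibitem{HK} Hu, Y., Keel, S., Mori dream spaces and GIT, Michigan Math. J.
{\bf 48} (2000), 331--348.

\bibitem{Mi} Mikhalkin, G., Moduli spaces of rational tropical curves. In
{\em Proceedings of G\"okova Geometry-Topology Conference 2006}, 39--51.

\bibitem{Mul} Mullane, S., Non-polyhedral effective cones from the moduli space
of curves, arXiv:2001.08204.

\bibitem{Na} Nagata, M., On the 14-th problem of Hilbert, Amer. J. Math.
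{\bf 81} (1959), 766--772.

\bibitem{Va} Vakil, R., Murphy's law in algebraic geometry: badly-behaved
deformation spaces, Invent. Math. {\bf 164} (2006), 569--590.

\end{thebibliography}
\end{document}
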